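# A modular semi-stable resolution for stacks of shtukas and for local models

Claude

*Autonomous unpublished manuscript*

## 1. Statement of the main result

Shimura varieties with parahoric level, and stacks of shtukas whose legs collide or meet the level, have singularities modelled on Schubert varieties in Beilinson–Drinfeld Grassmannians. We resolve these Schubert varieties by a moduli problem. The construction works in every characteristic, for any number of legs and any coweights.

Let $S$ be a regular Noetherian scheme and $X$ a smooth projective curve over $S$ with geometrically connected fibres. Let $y_1,\dots,y_m$ be disjoint sections, and let $\mathcal X\to X$ be the stack obtained by taking an $N_j$-th root of each $y_j$. The $N_j$ need not be invertible on $S$. Let $G$ be a reductive group scheme over $\mathcal X$. The stacky points encode parahoric level structures ([BS], [PR]; see 4.5).

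We fix coweights $\mu_1,\dots,\mu_n$ of $G$. By a coweight we mean a connected component of the étale $\mathcal X$-scheme of conjugacy classes of cocharacters. For split $G$ this is a dominant coweight.

Let $\mathrm{Gr}\to X^n$ classify points $x_1,\dots,x_n$ (the *legs*), a $G$-torsor $\mathcal E$ on $\mathcal X$, and a trivialization $\varphi$ of $\mathcal E$ away from the legs. It is ind-proper: locally it is a product of $\boldsymbol\mu_N$-fixed loci in the Grassmannians ([Z], §3) of cyclic covers of $X$. Let $M^\circ\subset \mathrm{Gr}$ be the locus where the $x_i$ and $y_j$ are all distinct and $\varphi$ has type exactly $\mu_i$ at $x_i$. Let $M$ be its closure.

The natural base for a resolution of $M$ is the Fulton–MacPherson space $X[n]$ of $n$ points distinct from each other and from the $y_j$ ([FM]). Let $\mathcal X[n]$ be obtained from it by taking $N_j$-th roots of the boundary divisors along which legs meet $y_j$. If $m=0$, then $\mathcal X[n]=X[n]$.

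Consider a morphism of smooth $S$-stacks with normal crossings boundaries. As in [AK], we call it *semi-stable* if, in smooth charts and up to a smooth morphism, it is given by equations
$$s_i=\prod_{e\in E_i}t_e .$$
Here the $s_i$ define the boundary of the target, the $t_e$ are boundary coordinates of the source, and the sets $E_i$ are non-empty and disjoint.

The following cases of the resolution problem have been treated before (see [PRS], §8).

- For hyperspecial level and minuscule coweights, an ordering of the legs gives a smooth convolution model. It depends on the ordering.
- With one leg, de Jong and Genestier [G1] resolved the Iwahori local models of $\mathrm{GSp}_4$ and $\mathrm{GSp}_6$. Faltings [F1], [F2] treated chains of two lattices, and also small signatures. For $\mathrm{GL}_5$ see [Go].
- Yang, Zachos and Zhao [YZZ1], [YZZ2] treated maximal parahoric level for symplectic and even orthogonal groups by explicit blow-ups. They ask for a moduli interpretation of their models.
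- Genestier [G2] proposed a log smooth resolution for $\mathrm{GL}_d$ and $\mathrm{GSp}_{2g}$ in all ranks. His proof rests on the smoothness of Lafforgue's compactifications of $\mathrm{PGL}_r^{N+1}/\mathrm{PGL}_r$, which was later found to fail in general ([L], erratum).

Our global result is the following.

**Theorem A.** *Let $S=\operatorname{Spec}\mathbb F_q$, and let $\mathrm{Sht}$ be the stack of $G$-shtukas on $\mathcal X$ with $n$ legs bounded by $M$. There is a canonical proper morphism $\widetilde{\mathrm{Sht}}\to\mathrm{Sht}$, which is an isomorphism over the locus corresponding to $M^\circ$, such that $\widetilde{\mathrm{Sht}}$ is semi-stable over $\mathcal X[n]$.*

It follows from a statement about $M$. In 2.3 we recall the smooth stack $\mathfrak M$ of expansions of $\mathcal X$, which is semi-stable over $\mathcal X[n]$ and does not depend on $G$. To each expansion $C$ we attach a stack $C^\sharp$ by iterated deformation to the normal cone.

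**Theorem B.** *Let $\widetilde M$ be the moduli stack of stable modifications of the trivial $G$-torsor on the stacks $C^\sharp$ (Definition 2.4.1).*

*a) $\widetilde M$ is an algebraic stack with finite diagonalizable stabilizers. The morphism $\widetilde M\to M$ is proper, and is an isomorphism over $M^\circ$, which is dense in $\widetilde M$.*

*b) $\widetilde M\to\mathfrak M$ is smooth. Hence $\widetilde M$ is smooth over $S$, the complement of $M^\circ$ is a relative normal crossings divisor, and $\widetilde M\to\mathcal X[n]$ is semi-stable.*

*c) $\widetilde M$ is compatible with change of $S$, with permutations of the pairs $(x_i,\mu_i)$, and with the action of sections of $G$ defined near the legs.*

*d) Let $G\to G'$ be a homomorphism with central kernel, and give $G'$ the images of the $\mu_i$. Extension of structure group defines a morphism $\widetilde M_G\to\widetilde M_{G'}$ over $\mathfrak M$. If $G\to G'$ is a closed immersion, so is this morphism, and its image is transversal to all boundary strata.*

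Restriction to an arc in $X^n$ gives the consequence for Shimura varieties.

**Corollary C.** *Let $\mathcal O$ be the ring of integers of a $p$-adic field, with uniformizer $\varpi$; the prime $p$ is arbitrary. Let $H$ be split reductive with simply connected derived group, let $\mu$ be minuscule, and let $\mathcal K$ be the parahoric group scheme of a point $\theta/N$ of the standard apartment, where $\theta$ is a cocharacter.*

*The local model of $(H,\mu,\mathcal K)$ has a modular $\mathcal K$-equivariant resolution by a regular log smooth tame stack, with local equations $\varpi=\text{unit}\cdot(t_1\cdots t_r)^N$. Its normalized base change to $\mathcal O[\varpi^{1/N}]$ is semi-stable. An embedding of such data $(H,\mu,\theta)$, with the same $N$, induces a closed immersion of resolutions transversal to all strata.*

The local model diagram carries this resolution to the Shimura variety, as in [G2], §1.

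*Remark.* The resolutions are tame stacks. For one leg we pass to algebraic spaces in 5.1. Weil restrictions, including wild ones, are covered after a finite extension of $\mathcal O$. We do not obtain regular models over the reflex field in the wild case (5.2).

Several ingredients are borrowed. Bundles on bubbled curves go back to Gieseker, and were used for general groups by Martens–Thaddeus [MT] and Solis [So]. The stack $[\{b\lambda=t\}/\mathbb G_m]$ is the test object for $S$-completeness in [AHH]. Properness comes from the classical transversal slices in the affine Grassmannian and their contraction by loop rotation (see [KWWY]).

Section 2 defines the moduli problem. Section 3 proves smoothness. Section 4 proves properness and deduces the statements above. Section 5 contains complements.

## 2. The moduli problem

### 2.1. Lifting invariants

Let $\Gamma$ be a diagonalizable group of finite type. We use two facts.

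**(L1)** Let $\Gamma$ act on a Noetherian affine scheme $\operatorname{Spec}B$, with $B^\Gamma$ henselian local. An invariant section of a smooth affine equivariant $B$-scheme over a non-empty invariant closed subscheme extends to an invariant section over $\operatorname{Spec}B$ ([AHR]; see also [W]).

**(L2)** Suppose that a $\Gamma$-group is complete for a filtration whose graded pieces are linear representations. Then every equivariant torsor under it has a fixed point. This follows from the vanishing of $H^1(\Gamma,-)$ on representations.

### 2.2. Elementary expansions

Let $D$ be a twisted nodal curve over a scheme $T$, with a morphism to $\mathcal X$. Let $\sigma\subset D$ be either a marked gerbe, of order $N$, or a section of the smooth locus away from the gerbes, in which case $N=1$. Near a point of $\sigma$ write $D=[U/\boldsymbol\mu_N]$, where $U$ is affine and has an étale coordinate $z$ of weight one defining $\sigma$.

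For $t\in\mathcal O(T)$, put
$$B=\mathcal O(U)[a,b,\lambda]/(z-a\lambda,\ t-b\lambda),\qquad \Theta=[\operatorname{Spec}B/\Gamma],\qquad \Gamma=\mathbb G_m\times\boldsymbol\mu_N .$$
The weights of $a,b,\lambda$ are $(1,1),(1,0),(-1,0)$. The morphism $\Theta\to D$ is an isomorphism outside the *centre* $z=t=0$, so $\Theta$ extends over all of $D$. It is flat over $T$ with reduced fibres. It has two distinguished open substacks:
$$\{\lambda\ne0\}=D,\qquad \{(a,b)\ne(0,0)\}=:D'.$$

The curve $D'$ is given by $zb=ta$ in $\mathbb P^1\times U$, modulo $\boldsymbol\mu_N$. We call it an *elementary expansion* of $D$. It is dense in every fibre of $\Theta$.

Over $t=0$, the curve $D'$ has a new component $\lambda=0$, the *bubble*, with coordinates $\zeta=a/b$ and $\eta=b/a$. The section or gerbe $\sigma$ lifts to $\zeta=0$. Over a complete local ring $R$ with $t$ in the maximal ideal, the new node has completed local ring
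$$A_t=R[[z,\eta]]/(z\eta-t).$$

By (L1), étale locally on $D$ the group $G$ is pulled back from its restriction $G_0$ to $z=0$. We make this identification throughout. A cocycle $\tau:\Gamma\to G_0$ then defines a *constant* torsor $\mathcal E_\tau$ on $\Theta$. By (L1) again, every $G$-torsor on $\Theta$ is constant, étale locally on $D$ near the centre.

The restriction of $\tau$ to $\mathbb G_m$ is a cocharacter $\nu$. Its conjugacy class is the *label* of the torsor. If we forget the action of $\boldsymbol\mu_N$, then $\mathcal E_\tau$ has frames $e_\lambda,e_a,e_b$ on the charts $\lambda\neq0$, $a\ne0$, $b\neq0$. We fix the sign of $\nu$ by
$$e_\lambda=e_a\,z^\nu,\qquad e_b=e_a\,\zeta^\nu. \tag{2.2.1}$$

Over an algebraically closed field $k$, a rational trivialization $\varphi$ has *type* $\nu$ at a smooth point if $\varphi(e)\in G(k[[z]])z^\nu G(k[[z]])$ for a local frame $e$. At a stacky point this is computed on the chart $U$.

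**Lemma 2.2.2.** *Let $T=\operatorname{Spec}k$ and $t=0$. Let $\mathcal E$ be a torsor on $\Theta$ with label $\nu$. Let $\varphi$ trivialize it on $D'$ outside finitely many smooth points, and put $\gamma=\varphi(e_a)$.*

*a) The type of $(\mathcal E|_D,\varphi)$ at the centre is $\nu$.*

*b) Suppose that $\varphi$ is regular on the bubble outside $\zeta=0$, and let $\nu'$ be its type at $\zeta=0$. Then $\nu\le\nu'$. Equality holds if and only if $\gamma(\eta)\zeta^\nu$ and $\gamma(0)\zeta^\nu$ define the same point of $G(k((\zeta)))/G(k[[\zeta]])$.*

*Proof.* The function $\gamma$ is regular at the node and $\varphi(e_\lambda)=\gamma z^\nu$. This proves (a).

For (b), we have $\varphi(e_b)=\gamma(\eta)\zeta^\nu$ on the bubble, with $\gamma\in G(k[\eta])$. The points $g_c=\gamma(c\eta)\zeta^\nu$ define a morphism from $\mathbb A^1$ to the affine Grassmannian. For $c\neq0$ they are loop rotations of $g_1$, so they have type $\nu'$. The point $g_0$ has type $\nu$. Hence $\nu\le\nu'$.

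Suppose that $\nu=\nu'$. Loop rotation contracts the orbit of type $\nu$ onto a flag variety. The resulting projection is affine and invariant under rotation. Thus $c\mapsto g_c$ extends to a morphism from $\mathbb P^1$ into one affine fibre, and is constant. The converse is clear. ∎

### 2.3. The stack of expansions

An *expansion* over $T$ is a twisted curve $C\to\mathcal X_T$ with sections $\tilde x_1,\dots,\tilde x_n$, again called legs, such that:

- étale locally on $T$, there is a sequence of elementary expansions $C=C_r\to\dots\to C_0=\mathcal X_T$;
- the legs lie in the smooth locus, and are disjoint from each other and from the lifted gerbes $\tilde y_j$;
- in each geometric fibre, some leg lies beyond each node.

Here "beyond" is as seen from the original component. Legs and gerbes are called *marked points*. Marked points and nodes are called *special points*.

We recall the standard deformation theory of these curves ([FM], [KKO]; for the twisted nodes, [AOV], Appendix A). Expansions form a smooth algebraic stack $\mathfrak M$ over $S$. On a smooth chart, the parameters $t_e$ of the nodes are part of a system of étale coordinates. The part of $\mathfrak M$ with at most $r$ nodes is of finite type.

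The stack $\mathcal X[n]$ is the open substack where each bubble has at least three special points. Contracting the other bubbles defines $\mathfrak M\to\mathcal X[n]$. The parameter of a node of the contracted curve is the product of the parameters of the nodes above it. So this morphism is semi-stable.

Every bubble has at least two special points. Automorphisms of a geometric fibre therefore act by rotating bubbles and twisted nodes. They act faithfully by scaling on the $t_e$, so the stabilizers of $\mathfrak M$ are diagonalizable.

Let $\Theta_k\supset C_{k-1},C_k$ be the stack of the $k$-th step. Gluing along open substacks, put
$$C^\sharp=\Theta_1\cup_{C_1}\Theta_2\cup_{C_2}\cdots\cup_{C_{r-1}}\Theta_r .$$
For $r=0$, put $C^\sharp=C$. The stack $C^\sharp$ is in general not separated, and it contains both $\mathcal X_T$ and $C$ as open substacks.

This stack does not depend on the choices. On a smooth chart of $\mathfrak M$, the pair $(z,t)$ is a regular sequence and $B$ is the extended Rees algebra of the centre. So $\Theta_k$ depends only on the blow-up $C_k\to C_{k-1}$. Steps with $t$ invertible change nothing. Two orderings of the steps differ by exchanges of blow-ups with disjoint centres, and these do not change the union. Hence $C^\sharp$ descends to $\mathfrak M$, and we define it over any $T$ by pull-back.

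By flatness and fibrewise density, *the complement of the legs in $C$ is schematically dense in $C^\sharp$, after any base change.*

### 2.4. Stable modifications

**Definition 2.4.1.** The stack $M^+$ classifies triples $(C,\mathcal E,\varphi)$, where

- $C$ is an expansion;
- $\mathcal E$ is a $G$-torsor on $C^\sharp$;
- $\varphi$ is a trivialization of $\mathcal E$ on the complement of the legs in $C$, which at $\tilde x_i$ lies in the open Schubert cell of type $\mu_i$.

At a geometric point, each node has the label of $\mathcal E$ on the corresponding $\Theta_k$. The label of a leg is the type of $\varphi$ there. Two nodes, or a node and a leg, are *parallel* if the same marked points lie beyond them; beyond a leg lies only that leg.

A triple is *stable* if parallel nodes and legs have pairwise distinct labels in each geometric fibre. We write $\widetilde M\subset M^+$ for the stable locus.

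Parallel nodes form a chain whose consecutive members bound a bubble with two special points. By Lemma 2.2.2, their labels increase weakly as one moves away from $\mathcal X$. Stability says that they increase strictly.

The label of a node $e$ is locally constant along $t_e=0$. So the unstable locus is closed, and $\widetilde M$ is open in $M^+$.

Every centre lies over a leg. Restriction of $(\mathcal E,\varphi)$ to $\mathcal X_T\subset C^\sharp$ therefore gives a morphism $M^+\to\mathrm{Gr}$. The locus without nodes is $M^\circ$.

**Lemma 2.4.2.** *A stable triple lying over a point of $M^\circ$ has no nodes.*

*Proof.* A node over $x_i$ is parallel to the leg $\tilde x_i$. By Lemma 2.2.2 (a), the first such node has as label the type of the given point at $x_i$, which belongs to $\mu_i$. The label of the leg also belongs to $\mu_i$. The two Schubert cells thus have the same dimension, so the inequality between these labels cannot be strict. ∎

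## 3. Smoothness

### 3.1. Algebraicity

**Lemma 3.1.1.** *In the situation of 2.2, the restriction morphism $\mathrm{Bun}_G(\Theta/T)\to\mathrm{Bun}_G(D/T)$ is algebraic, quasi-separated and locally of finite presentation. It is quasi-compact on the locus where the label, if $t=0$, lies in a given finite set.*

*Proof.* The cocycles $\tau$ form a smooth $T$-scheme on which $G_0$ acts with open orbits ([SGA3], XI, §§4–5). There are finitely many orbits for each label, since cocycles on $\boldsymbol\mu_N$ form a scheme of finite type. Working locally on $T$, we may fix $\tau$ and consider the open substack of torsors locally isomorphic to $\mathcal E_\tau$.

Let $\mathcal A$ and $\mathcal A'$ be the étale sheaves of automorphisms of $\mathcal E_\tau$ and of $\mathcal E_\tau|_D$, on the coarse curve near $\sigma$. Their sections are the graded homomorphisms from $\mathcal O(G_0)$ to $B$ and to $B[1/\lambda]$, where $\Gamma$ acts on $G_0$ through the twist by $\tau$. Choose a finite homogeneous presentation of $\mathcal O(G_0)$. Choose $c\geq1$ at least as large as the $\mathbb G_m$-degrees of its generators and relations.

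The ring $\mathcal O_T[a,b,\lambda]/(t-b\lambda)$ has a basis consisting of the monomials $a^i\lambda^l$ and $a^ib^l$. Hence $B_j$ is free over $\mathcal O(U)$ on $\lambda^{-j}$ when $j\le0$. For $j\le c$, it follows that $a^cB_{j-c}$ maps isomorphically onto $a^cB[1/\lambda]_{j-c}$. Therefore
$$B_j=B[1/\lambda]_j\times_{(B[1/\lambda]/a^c)_j}(B/a^c)_j\qquad(j\le c).$$
This remains true after any base change. Applying it to the generators and relations, we obtain
$$\mathcal A=\mathcal A'\times_{J'}J,$$
where $J$ and $J'$ are the automorphism groups of $\mathcal E_\tau$ on $\{a^c=0\}\subset\Theta$ and on $\{z^c=0\}\subset D$.

The graded pieces of $B/a^c$ and of $B[1/\lambda]/a^c$ are finite free over $\mathcal O_T$. So $J$ and $J'$ are affine of finite presentation over $T$. They are smooth by (L2). The map $\mathcal A'\to J'$ is surjective by (L1). Consequently the extensions of $\mathcal E_\tau|_D$ to $\Theta$ that are locally isomorphic to $\mathcal E_\tau$ form the stack $[J'/J]$. The lemma follows. ∎

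The stack $\mathrm{Bun}_G(\mathcal X)$ is algebraic, so $\mathrm{Bun}_G(C^\sharp/\mathfrak M)$ is algebraic too. Let $Z\to\mathfrak M$ be the product of the open Schubert cells at the legs of $C$. It is smooth and of finite type, and
$$M^+=Z\times_{\mathrm{Bun}_G(C/\mathfrak M)}\mathrm{Bun}_G(C^\sharp/\mathfrak M).\tag{3.1.2}$$
Thus $M^+$ is algebraic, quasi-separated and locally of finite type.

By the schematic density in 2.3, a pair $(\mathcal E,\varphi)$ on a fixed $C$ has no automorphisms. So $M^+\to\mathfrak M$ is representable, and the stabilizers of $M^+$ are diagonalizable.

### 3.2. Deformations

**Proposition 3.2.1.** *The morphism $M^+\to\mathfrak M$ is smooth.*

*Proof.* Let $R\to R/I$ be a small extension of Artinian local rings with algebraically closed residue field. Suppose given an expansion $C$ over $R$ and a pair $(\mathcal E,\varphi)$ over $R/I$. Since $Z$ is smooth over $\mathfrak M$, the pair lifts on $C_r=C$. We extend the lift to $\Theta_r,\dots,\Theta_1$ in turn, allowing ourselves to correct it at each step.

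Suppose that we have a lift on $C_k\cup\Theta_{k+1}\cup\dots\cup\Theta_r$. Choose a neighbourhood $V\subset C_{k-1}$ of the centre with affine coarse space, and let $V'\subset C_k$ be its inverse image. Coherent sheaves on $\Theta_k|_V$ have no higher cohomology, so $\mathcal E$ lifts on $\Theta_k|_V$.

We now have two lifts on $V'$, and it suffices to make them isomorphic. Their difference is a class
$$\delta\in H^1(V'_0,\operatorname{ad}\mathcal E)\otimes I,$$
where the subscript $0$ denotes the closed fibre.

Let $\Sigma\subset V'_0$ be the finite set of images of the legs, and let $\Omega\subset V'$ be a neighbourhood of $\Sigma$ with affine coarse space. Write $\mathfrak g=\operatorname{Lie}G$. Any $\xi\in H^0(\Omega_0,\mathfrak g)\otimes I$ gives another lift on $C_k\cup\Theta_{k+1}\cup\dots\cup\Theta_r$. To obtain it, keep the torsor above $\Omega$, replace $\varphi$ there by $(1+\xi)\varphi$, and reglue using the trivializations. The types at the legs do not change.

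Inside the rational sections of $\mathfrak g$ on $V'_0$, form the coherent sheaf $\mathcal F=\mathfrak g+\operatorname{ad}\mathcal E$. Up to sign, the regluing changes $\delta$ by the image of $\xi$ under
$$H^0(\Omega_0,\mathfrak g)\longrightarrow H^0(\mathcal F/\operatorname{ad}\mathcal E)\longrightarrow H^1(V'_0,\operatorname{ad}\mathcal E).$$
The first map is surjective, since $\mathcal F/\operatorname{ad}\mathcal E$ is a quotient of $\mathfrak g$ supported on $\Sigma$.

The bundle $\mathfrak g$ is pulled back from $V_0$ and the bubble is rational, so $H^1(V'_0,\mathfrak g)=0$. Since $\mathcal F/\mathfrak g$ has finite support, $H^1(V'_0,\mathcal F)=0$. So the second map is surjective too. A suitable $\xi$ therefore kills $\delta$. ∎

In particular $M^+$ is regular and $M^\circ$ is dense in it. Hence $M^+\to\mathrm{Gr}$ factors through $M$.

### 3.3. Boundedness

From now on, $R$ denotes a complete discrete valuation ring with valuation $v$, maximal ideal $\mathfrak m$ and algebraically closed residue field $k$.

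Consider an iterated elementary expansion $D$ of $\mathcal X_R$ with unchanged generic fibre. Suppose given legs in its smooth locus and a pair $(\mathcal E,\varphi)$ on $D$ whose generic fibre lies in $M^\circ$. Let $P$ be a closed point through which some leg passes. Take for $z$ the coordinate of the gerbe if $P$ lies on one, and otherwise an equation of one of the legs through $P$.

The legs through $P$ have equations $z^N=x_i$ with $x_i\in\mathfrak m$. Put
$$E(z)=\prod_i(z^N-x_i).$$

Fix a finite family of charts of $\mathcal X$ splitting $G$, and an embedding of each split form in some $\mathrm{SL}_d$ over $\mathbb Z$. Let $h$ bound the absolute values of the weights of all the $\mu_i$. If $e$ is a frame of $\mathcal E$ over $R[[z]]$, the matrix $E^h\varphi(e)$ is regular in codimension one, hence regular. On the closed fibre, $\varphi(e)$ therefore has a pole of order at most $hNn$. We conclude:

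**(3.3.1)** *The type of $\varphi$ at $P$ belongs to a finite set depending only on $\mathcal X$, $G$ and the $\mu_i$.*

**Proposition 3.3.2.** *The stack $\widetilde M$ is of finite type over $S$.*

*Proof.* Every point of $M^+$ is a specialization of a point of $M^\circ$. By (3.3.1) and Lemma 2.2.2 (a), only finitely many labels occur. Stability then bounds the number of nodes. The restriction of $\mathcal E$ to $\mathcal X$ comes from $M$, so it lies in a quasi-compact open part of $\mathrm{Bun}_G(\mathcal X)$. Now apply Lemma 3.1.1 and (3.1.2). ∎

## 4. Properness

The stack $\widetilde M$ is quasi-separated and of finite type, and $M^\circ$ is dense in it. So it suffices to check the valuative criteria for rings $R$ as in 3.3 whose generic point maps to $M^\circ$, allowing extensions of $R$ ([SP], Tags 0E95 and 0CQM).

### 4.1. A normal form

Keep the notation $D,P,z,E$ of 3.3. Let $\Lambda$ be the $\mathfrak m$-adic completion of $R((z))$. The polynomial $E$ is a unit in $\Lambda$. For non-zero $t\in\mathfrak m$, the substitution $\eta=t/z$ embeds $A_t$ in $\Lambda$.

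Let $\Lambda^-\subset\Lambda$ be the $\mathfrak m$-adic completion of $R[z^{-1}]$. Let $L^-$ be the group of elements of $G(\Lambda^-)$ congruent to $1$ modulo $\mathfrak m z^{-1}$. For a cocharacter $\nu$, put
$$W_\nu=L^-\cap z^\nu L^-z^{-\nu}.$$

**Lemma 4.1.1.** *There are a cocharacter $\nu$ of $G_0$, a frame $e$ of $\mathcal E$ over $R[[z]]$, and elements $g\in G(R[[z]])$ and $w\in W_\nu$ such that*
$$\varphi(e)=g\,w\,z^\nu .$$
*Moreover $\nu$, $g$ and $w$ can be chosen invariant under $\boldsymbol\mu_N$.*

*Proof.* First work over $k$. The pair $(\mathcal E,\varphi)$ is a $\boldsymbol\mu_N$-fixed point of some orbit in the affine Grassmannian. Its projection to the flag variety is an invariant parabolic subgroup. The cocharacters of the given class that define this subgroup form a torsor under its unipotent radical. By (L2), one of them, $\nu$, is invariant.

The elements $g\equiv1\pmod z$ carrying $z^\nu$ to our point form a torsor under the stabilizer of $z^\nu$ in the first congruence subgroup. By (L2), one of them is invariant. Define $e$ by $\varphi(e)=gz^\nu$. Using (L1) and the smoothness of $G_0^{\boldsymbol\mu_N}$, lift $\nu$, $g$ and $e$ to $R$ with the same equivariance. The required identity now holds modulo $\mathfrak m$, with $w=1$.

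Suppose that it holds modulo $\mathfrak m^l$. The error in $\varphi(e)z^{-\nu}=gw$ is an invariant element of $\mathfrak g_k((z))\otimes\mathfrak m^l/\mathfrak m^{l+1}$. Decompose $\mathfrak g_k=\bigoplus\mathfrak g_s$ under $\nu$. Then
$$\mathfrak g_k((z))=\mathfrak g_k[[z]]+\mathfrak w+\operatorname{Ad}(z^\nu)\,\mathfrak g_k[[z]],\qquad \mathfrak w=\bigoplus_{j<\min(0,s)}\mathfrak g_s z^j .$$
The three summands are stable under $\boldsymbol\mu_N$, so the error is a sum of three invariant terms.

These terms lift to the groups $G(R[[z]])$, $W_\nu$ and $z^\nu G(R[[z]])z^{-\nu}$ respectively. For $W_\nu$, use the elements $x_\alpha(cz^j)$ and $\chi(1+cz^j)$ with $c\in\mathfrak m^l$, where $\alpha$ is a root and $\chi$ a cocharacter of a maximal torus containing $\nu$. By (L2), the lifts can be chosen invariant. Use them to correct $g$, $w$ and $e$. The corrections converge $\mathfrak m$-adically. ∎

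### 4.2. Existence

Start with an $R$-point of $M$ whose generic fibre lies in $M^\circ$, and put $D=\mathcal X_R$. We describe a step to be performed at each point $P$ as in 3.3.

Take the normal form of Lemma 4.1.1. For large $h'$, put $Q=(zE)^{h'}$ and $f=\deg Q$. The matrix $Qw=Qg^{-1}\varphi(e)z^{-\nu}$ has entries in $R[[z]]$. Since $w\in L^-$, it is a polynomial:
$$Qw=z^f+c_1z^{f-1}+\dots+c_f,\qquad c_j\in\mathrm{Mat}_d(\mathfrak m).$$
Set
$$\rho=\min\Big(\min_i\frac{v(x_i)}N,\ \min_j\frac{v(c_j)}j\Big)>0 .$$

Suppose first that $\rho=\infty$. The marked points are generically distinct, so there is no gerbe at $P$ and only one leg, namely $z=0$. Moreover $w=1$. Thus $\varphi(e)=gz^\nu$ lies in the open Schubert cell over $R$, and nothing needs to be done at $P$.

Otherwise, extend $R$, choose $t$ with $v(t)=\rho$, and form the corresponding $\Theta\supset D'$. We have
$$w=\frac{1+\sum_j(c_j/t^j)\,\eta^j}{\prod_i\big(1-(x_i/t^N)\,\eta^N\big)^{h'}}\ \in\ G(R[[\eta]]).\tag{4.2.1}$$
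So $\gamma=gw$ belongs to $G(A_t)$. The legs avoid the new node, since $t^N$ divides each $x_i$.

On the part of $\Theta$ over $R[[z]]$, take the constant torsor with cocharacter $\nu$ for which $e_a$ is $\boldsymbol\mu_N$-invariant. Glue it to $\mathcal E$ by $e_\lambda=e$. This is equivariant because $\varphi(e)z^{-\nu}$ is invariant. By formal gluing we obtain an extension of $\mathcal E$ to $\Theta$.

By (2.2.1), $\varphi(e_a)=\gamma$. So $\varphi$ is regular at the node, and hence at the generic point of the bubble. Since $D'$ is normal and torsors are affine, $\varphi$ extends to the complement of the legs in $D'$. We may therefore repeat the step on $D'$.

It remains to show that each step makes progress. There are two cases.

*Case 1: some $x_i/t^N$ is a unit.* That leg meets the bubble away from $\zeta=0$, while a marked point passes through $\zeta=0$. So each point of the bubble carries strictly fewer marked points than $P$ did.

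*Case 2: all $x_i/t^N$ lie in $\mathfrak m$.* All the legs then meet the bubble at $\zeta=0$. By the choice of $\rho$, the reduction $\bar w\in G(k[\eta])$ of (4.2.1) is not $1$.

In a basis of eigenvectors for $\nu$, the condition $z^{-\nu}wz^\nu\in L^-$ bounds from below the order at $\eta=0$ of each entry of $w-1$. These bounds persist under reduction. Hence $\zeta^{-\nu}\bar w\zeta^\nu-1$ is a non-zero polynomial in $\eta$ without constant term. In particular $\zeta^{-\nu}\bar w\zeta^\nu\notin G(k[[\zeta]])$. On the bubble $\gamma=\bar g(0)\bar w$, so Lemma 2.2.2 (b) shows that the type at $\zeta=0$ is strictly larger than $\nu$.

By (3.3.1), Case 2 can occur only finitely many times in succession. So the process ends, with an $R$-point of $M^+$. Consecutive parallel labels arise only from Case 2, where they increase strictly. The point is therefore stable.

### 4.3. Uniqueness

First fix $(\mathcal E,\varphi)$ on $D$ and a non-zero $t\in\mathfrak m$. There is at most one extension of $\mathcal E$ to $\Theta$ for which $\varphi$ is regular at the generic point of the bubble. Indeed, two such extensions are identified on $\lambda\neq0$. Their trivializations extend this identification over the generic point of $\lambda=0$. It then extends everywhere, because $\Theta$ is normal and the scheme of isomorphisms is affine.

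Now take two stable $R$-points with the same generic fibre in $M^\circ$. They have the same image in $M(R)$. Suppose that they agree up to an intermediate curve $D$, and consider a point $P$ of $D$.

If one of them has no bubble at $P$, then either no leg passes through $P$, or a single leg passes and the modification at $P$ lies in its open cell. The other then has no bubble at $P$ either, by the argument of Lemma 2.4.2.

Suppose that both have a bubble at $P$. The section or gerbe $z=0$ lies beyond the first node in each. So their first steps have centres $(z,t)$ and $(z,t')$. Assume that $v(t')>v(t)$.

The second point shows that $t'^N$ divides every $x_i$. So all marked points through $P$ meet the $t$-bubble at $\zeta=0$. It also gives, by (2.2.1), a frame with $\varphi(e')=\gamma'z^{\nu}$ and $\gamma'\in G(A_{t'})$. Under the map
$$A_{t'}\to A_t,\qquad \eta'\mapsto(t'/t)\,\eta,$$
the element $\gamma'$ becomes constant on the $t$-bubble.

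By the first paragraph, applied on the chart over $R[[z]]$, the torsor of the first point on $\Theta$ is the constant one glued by $e_\lambda=e'$. By Lemma 2.2.2 (b), its type at $\zeta=0$ is again $\nu$. So the next node or leg is parallel to the first node and has the same label. This contradicts stability.

Hence $v(t)=v(t')$. The two first steps coincide, and so do the torsors on them. By induction the two points are isomorphic.

### 4.4. Proof of Theorems A and B

By 4.2 and 4.3, $\widetilde M\to M$ is proper. Its stabilizers are proper and diagonalizable, hence finite. With Lemma 2.4.2 and Proposition 3.2.1, this proves B (a) and (b).

Part (c) is clear from the definition. A section of $G$ on an étale neighbourhood of the legs acts by the regluing used in 3.2.

For (d), extension of structure group gives $M^+_G\to M^+_{G'}$ over $\mathfrak M$. We check that it preserves stability. The sum of the squares of the weights in a faithful representation of $G'$ is a Weyl-invariant semi-definite form on the cocharacters of $G$. It is definite on the coroot lattice, since the kernel is central. For dominant $\nu<\nu'$ we get
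$$\|\nu'\|^2-\|\nu\|^2=2(\nu,\nu'-\nu)+\|\nu'-\nu\|^2>0 .$$
So $\nu$ and $\nu'$ remain non-conjugate in $G'$.

If $G\subset G'$ is closed, a reduction of a $G'$-torsor on $C^\sharp$ to $G$ is determined on a schematically dense open, where it is prescribed by $\varphi$. Thus $\widetilde M_G\to\widetilde M_{G'}$ is a proper monomorphism, hence a closed immersion. Both stacks are smooth over $\mathfrak M$, which gives the transversality.

For Theorem A, apply Theorem B over smooth charts of $\mathrm{Bun}=\mathrm{Bun}_G(\mathcal X)$, to the automorphism group of the universal torsor $\mathcal E_0$. By (c), we obtain a proper modification $\widetilde{\mathrm{Hk}}$ of the bounded Hecke stack. It is smooth over $\mathrm{Bun}\times\mathfrak M$ by the map $(\mathcal E_0,C)$.

Let $\widetilde{\mathrm{Sht}}$ classify points of $\widetilde{\mathrm{Hk}}$ together with an isomorphism $\mathcal E_0\simeq\mathrm{Frob}^*(\mathcal E|_{\mathcal X})$. It is the base change of this modification to $\mathrm{Sht}$. Over a square-zero thickening, the Frobenius pull-back of a torsor depends only on its reduction. Lifting a point of $\widetilde{\mathrm{Sht}}$ with prescribed $C$ therefore amounts to lifting a point of $\widetilde{\mathrm{Hk}}$ with prescribed $(\mathcal E_0,C)$, which is possible. This is the usual argument, as in [V]. So $\widetilde{\mathrm{Sht}}\to\mathfrak M$ is smooth, and Theorem A follows. ∎

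### 4.5. Proof of Corollary C

Take $X=\mathbb P^1_{\mathcal O}$ with coordinate $u$, a root of order $N$ at $u=0$, and $n=1$. The cocharacter $\theta$ turns the root line bundle into an $H$-torsor. Let $G$ be its automorphism group.

The direct image of $G$ on $\mathbb A^1_{\mathcal O}$ is smooth and affine. Its fibres are connected because $H_{\rm der}$ is simply connected. It is the group scheme that [PZ] attaches to $\theta/N$, and it restricts to $\mathcal K$ along $u=\varpi$. The local model is the closure of the generic fibre of $M^\circ|_{u=\varpi}$. For $\mathrm{GL}_d$ and $\mathrm{GSp}_{2g}$, torsors on $\mathcal X$ are periodic lattice chains, and this is the flat closure of the model considered in [G2].

Here $\mathcal X[1]=\mathcal X$, with boundary coordinate $s=u^{1/N}$. By Theorem B, $s=t_1\cdots t_r$ in smooth charts of $\widetilde M$. Hence $\widetilde M|_{u=\varpi}$ is flat and regular, with the stated equations. Since $\mu$ is minuscule, its generic fibre is that of the local model.

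It is log smooth, because the root stack has the log smooth chart $u=\epsilon s^N$ with $\epsilon\in\mathbb G_m$. The pull-back along $s=\varpi^{1/N}$ has equations $t_1\cdots t_r=\varpi^{1/N}$. This pull-back is regular, and is finite and birational over the base change, so it is the normalized base change.

Finally, étale locally on $\mathcal K$, the universal element lifts to a section of $G$ near the leg, and this section acts by B (c). As $\mu$ is minuscule, two lifts act in the same way on the generic fibre. The identification extends uniquely, because the source is normal and the target has finite diagonal. So $\mathcal K$ acts. The last assertion of the corollary is B (d). ∎

## 5. Complements and remarks

### 5.1. Algebraic spaces

Bergh [B] proves the following. Let a smooth stack of finite type over $S$ have finite diagonalizable inertia and an ordered simple normal crossings boundary. Then a sequence of smooth blow-ups and root constructions makes its coarse space smooth, with simple normal crossings boundary. The sequence is functorial for smooth stabilizer-preserving morphisms.

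Apply this to $\widetilde M$ in the situation of 4.5, over $\mathbb A^1_{\mathcal O}$. By stability, the boundary divisor with a given label is smooth, so the boundary is simple and can be ordered by labels. We obtain a smooth algebraic space $Y$, proper over $M$ and unchanged over $M^\circ$.

By functoriality, the action of sections of $G$ and the rotation $u\mapsto cu$ lift to $Y$. The rotation gives a logarithmic vector field on which $d\log u$ takes the value $1$. So $Y\to(\mathbb A^1,0)$ is log smooth. Its fibre along $u=\varpi$ is a regular, log smooth, $\mathcal K$-equivariant resolution by an algebraic space. This is the kind of resolution sought in [G2].

### 5.2. Weil restrictions

Consider the Weil restriction of $H$ along a totally ramified extension of degree $n$. Over a splitting field, its local model is obtained from $M$ by placing the $n$ legs at the roots of an Eisenstein polynomial and taking the flat closure ([Le]). After a further finite extension, this arc lifts to $\mathcal X[n]$. The pull-back of $\widetilde M$ is then a modular resolution, locally a product of equations $\prod_{e\in E_i}t_e=\varpi_i$. No tameness of the extension is needed.

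For a wild extension, the Galois group can fix points of the special fibre. The quotient then has wild quotient singularities, which we do not resolve. So the conjecture of Pappas over the reflex field ([YZZ2], §1) is not settled here for such groups.

### 5.3. An example

Take $H=\mathrm{GL}_2$, $\mu=(1,0)$, Iwahori level and $N=2$. Near the crossing point, $M$ is given by $xy=u$. The type on the double cover is $(1,1)$ at the crossing point and $(2,0)$ elsewhere on $u=0$. The stable chains of labels are therefore $(1,1)$, $(2,0)$, and $(1,1)<(2,0)$. They correspond to the exceptional curve over the crossing point, to the two old branches, and to the points where these meet the exceptional curve. At such a point $u=(t_1t_2)^2$.
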